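\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Arg}{Arg}

\title[Nonradial magnetic vortices]{Entire nonradial solutions of every degree for the magnetic Ginzburg--Landau system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finite energy solutions of the system
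\[
\begin{cases}
-\Delta_A\psi=\frac\lambda2(1-|\psi|^2)\psi&\text{in }\R^2,\\
\curl^*\curl A=\im(\bar\psi\nabla_A\psi)&\text{in }\R^2.
\end{cases}
\]
For every $\lambda>1$ and every integer $n$, including $0$ and $\pm1$, we find infinitely many nonradial solutions of degree $n$. We also show that each radial vortex of degree $|n|\ge3$ is degenerate for some $\lambda>1$, and that nonradial solutions bifurcate from it.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns nonradial solutions of the magnetic Ginzburg--Landau, or abelian Higgs, system
\begin{equation}\label{GL}
\begin{cases}
-\Delta_A\psi=\frac\lambda2(1-|\psi|^2)\psi&\text{in }\R^2,\\
\curl^*\curl A=\im(\bar\psi\nabla_A\psi)&\text{in }\R^2,\\
\E(\psi,A)<\infty.
\end{cases}
\end{equation}
Here $\psi:\R^2\to\C$, $A:\R^2\to\R^2$, $\nabla_A=\nabla-iA$, the magnetic field is $B=\curl A$, $\curl^*B=(\partial_2B,-\partial_1B)$, and
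\[
\E(\psi,A)=\frac12\int_{\R^2}|\nabla_A\psi|^2+B^2+\frac\lambda4(1-|\psi|^2)^2 .
\]
The range $\lambda>1$ describes superconductors of type II. The system is invariant under rigid motions, under the conjugation $(\psi,A)\mapsto(\bar\psi,-A)$ and under the \emph{gauge transformations} $(\psi,A)\mapsto(e^{i\chi}\psi,A+\nabla\chi)$. Every solution has a \emph{degree} $n\in\Z$, the winding number of $\psi$ at infinity; see \cite{JT}.

In each degree there is a radial solution, the \emph{$n$-vortex} of Plohr \cite{P} and Berger and Chen \cite{BC},
\begin{equation}\label{vortex}
v_n=\bigl(f(r)e^{in\theta},\ n\,a(r)\nabla\theta\bigr),\qquad v_0=(1,0).
\end{equation}
The first question in the classification of solutions is the following.
\begin{itemize}
\item[(Q1)] Given $\lambda$ and $n$, is $v_n$ the only solution of degree $n$, up to the invariances?
\end{itemize}

For $\lambda=1$ the answer is due to Taubes \cite{T1,T2}: a solution has energy $\pi|n|$ and is determined by its $|n|$ zeros, which are arbitrary. Thus uniqueness holds exactly when $|n|\le1$. For the equation without magnetic field, $-\Delta u=(1-|u|^2)u$ with $1-|u|^2\in L^2$, uniqueness was proved in degree $0$ by Brezis, Merle and Rivi\`ere \cite{BMR} and in degree $\pm1$ by Mironescu \cite{Mi}. The higher degrees are Open Problem 2.4 of Brezis \cite{B}, and Chen, Liu, Wei and Yang \cite{CLWY} recently gave a counterexample of degree $8$ or $9$.

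For $\lambda>1$, Gustafson and Sigal \cite{GS} showed that $v_n$ is stable if $|n|=1$ and unstable if $|n|\ge2$. Rivi\`ere \cite{R} identified the minimizers of degree one when $\lambda$ is large. The work closest to ours is that of Ting and Wei \cite{TW}, who constructed nonradial solutions of \eqref{GL} by gluing a large number of vortices and antivortices. There the number of vortices, and with it the degree, is dictated by the balancing conditions. To our knowledge (Q1) has remained open for a prescribed degree. In particular it was not known whether the uniqueness theorems in degrees $0$ and $\pm1$ extend to $\lambda>1$.

A local version of the question is raised among the ``Further questions'' of \cite{N2}, where the vortex of degree two is shown to be nondegenerate.
\begin{itemize}
\item[(Q2)] For $n\ge3$ and $\lambda>1$, is $v_n$ nondegenerate? Is the lower bound $2(n-1)$ for its Morse index, which comes from \cite{GS}, sharp?
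\end{itemize}

We have two goals. The first is to answer (Q1) throughout the type II range: for \emph{every} $\lambda>1$ and \emph{every} $n$ there are infinitely many solutions. The second is to show that for every $n\ge3$ both parts of (Q2) fail at suitable values of $\lambda$, and that the degeneracy produces nonradial solutions arbitrarily close to $v_n$.

Both proofs start from an idea of Gladiali, Grossi and Troestler \cite{GGT}, who studied systems with critical Sobolev growth. They impose \emph{even} symmetries on one part of the unknown and \emph{odd} symmetries on the other, together with periodicity in an angle. This removes the kernel generated by the invariances, and whatever kernel survives is nonradial. We use such spaces in two ways, according to the period $2\pi/k$. When $k$ is slightly larger than $n$, the first Fourier mode of the space changes sign as $\lambda$ grows, and there is a bifurcation. When $k$ is large, $v_n$ is a strict local minimum in the space, however unstable or degenerate it may be outside. We can then surround it by a necklace of vortices of total degree zero.

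The balancing of chains under tension against chains under compression goes back to Kapouleas \cite{K} and to Musso, Pacard and Wei \cite{MPW}, and it is also the mechanism of \cite{TW}. What is needed here in addition is a configuration which is \emph{neutral} and has a symmetry of arbitrarily high order. Ours has ten vortices per period, whatever $k$ is.

\section{The main results}

We identify $\R^2$ with $\C$, both for points and for values of $A$. A solution is called \emph{nonradial} if there is no point about which both $|\psi|$ and $B$ are radially symmetric. This notion is gauge invariant.

Given $n\in\Z$ and $k\ge2$, put $\omega=e^{2\pi i/k}$ and consider the conditions
\begin{equation}\label{sym}
\begin{aligned}
\psi(\omega x)&=\omega^n\psi(x),&\qquad A(\omega x)&=\omega A(x),\\
\psi(\bar x)&=\overline{\psi(x)},&A(\bar x)&=-\overline{A(x)} .
\end{aligned}
\end{equation}
If $\psi=e^{in\theta}(u_1+iu_2)$ and $A=e^{i\theta}(A_r+iA_\theta)$, they say that the four components have period $2\pi/k$ in $\theta$, that $u_1,A_\theta$ are even, and that $u_2,A_r$ are odd.

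\begin{theorem}\label{main}
Let $\lambda>1$ and $n\in\Z$. There is $k_0$ such that, for every $k\ge k_0$, System \eqref{GL} has a smooth nonradial solution $u_k$ of degree $n$ which satisfies \eqref{sym}. Moreover
\begin{equation}\label{energy}
\E(u_k)=\E(v_n)+10k\,\E(v_1)+o(1)\qquad\text{as }k\to\infty .
\end{equation}
In particular, in every degree there are infinitely many solutions which are distinct modulo the invariances.
\end{theorem}

\begin{remark}\label{shape}
Up to an exponentially small error in $H^1$, $u_k$ is the superposition of $v_n$ and of vortices of degree $\pm1$ at the points $r_j\omega^l$ and $s_je^{i\pi/k}\omega^l$, $0\le l<k$. Their degrees are as follows.
\[
\begin{array}{c|ccccccc}
j&0&1&2&3&4&5&6\\ \hline
r_j&+1&-1&+1&-1&+1&-1&+1\\
s_j&-1&&&-1&&&+1
\end{array}
\]
With $\mu_*=\frac13\log\frac{1+\sqrt5}2$ one has $r_0\sim\mu_*k^2/\pi^2$, $r_j-r_{j-1}\sim\mu_*k/\pi$ and $s_j=r_j\cos(\pi/k)+o(1)$.
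\end{remark}

Thus Taubes' uniqueness of the vacuum and of the one-vortex is lost as soon as $\lambda>1$, and the degree gives no upper bound on the energy.

We turn to (Q2), writing $v_n^\lambda$ when the parameter matters. The vortex is \emph{degenerate} if the kernel of $\E''(v_n)$ in $H^1$ is larger than the space generated by gauge transformations and translations. By conjugation it is enough to treat positive degrees.

\begin{theorem}\label{bif}
Let $n\ge3$. For every integer $k$ with
\begin{equation}\label{range}
n+1\le k\le\max\{n+1,\tfrac43n-1\}
\end{equation}
there is $\lambda_{n,k}>1$, strictly increasing in $k$, at which the $n$-vortex is degenerate. Moreover there is a continuous curve $[0,\e_0)\ni\e\mapsto(\lambda(\e),u(\e))$ of solutions of \eqref{GL}, of degree $n$ and satisfying \eqref{sym}, such that $\lambda(0)=\lambda_{n,k}$ and
\begin{equation}\label{expansion}
u(\e)=v_n^{\lambda(\e)}+\e Z+o(\e)\quad\text{in }H^1 .
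\end{equation}
Here $Z\ne0$ has the form
\begin{equation}\label{mode}
Z=\bigl(e^{in\theta}(\phi_1e^{-ik\theta}+\phi_2e^{ik\theta}),\ ie^{i\theta}(\phi_3e^{-ik\theta}+\phi_4e^{ik\theta})\bigr)
\end{equation}
with real radial functions $\phi_j$. For $\e>0$ the solution $u(\e)$ is nonradial.
\end{theorem}

The estimates behind this theorem also give the following.

\begin{corollary}\label{index}
Let $n\ge3$ and $M=\lfloor n/3\rfloor$. For all large $\lambda$, the Morse index of $v_n^\lambda$ is at least $\max\{2n,M(M+1)\}$.
\end{corollary}

\begin{remark}
In view of \cite{GS,N2}, the restriction $n\ge3$ in Theorem \ref{bif} cannot be removed. Our bifurcation result is local, and we say nothing about (Q1) for $\lambda<1$. For the Morse indices of vortices of low degree without magnetic field, see \cite{dP,Re}.
\end{remark}

Section \ref{s3} collects what we need about the vortices and the second variation. In Section \ref{s4} we study the symmetric spaces and prove Theorem \ref{bif} and Corollary \ref{index}. Section \ref{s5} contains the proof of Theorem \ref{main}.

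\section{Preliminaries and functional setting}\label{s3}

We begin with the known properties of the profiles.

\begin{proposition}[\cite{P,BC}, see also \cite{GS}]\label{profiles}
Let $n\ge1$ and $\lambda>0$. The energy has a minimizer among the configurations \eqref{vortex} with $f\ge0$. Any such minimizer is a smooth solution of \eqref{GL}, with $0<f,a<1$ and $f',a'>0$ for $r>0$. At the origin $f\sim cr^n$ and $a\sim c'r^2$ with $c,c'>0$. At infinity $1-f$ and $1-a$ decay exponentially.
\end{proposition}

Put $q=n(1-a)/r$. Then $(rq)'=-rB$, $B'=-f^2q$, and
\begin{equation}\label{ode}
-\Delta f+q^2f=\tfrac\lambda2(1-f^2)f,\qquad -\Delta q+r^{-2}q+f^2q=0 .
\end{equation}
Let $I_\nu,K_\nu$ be the modified Bessel functions. Comparison in \eqref{ode} gives, for $r\ge1$ and any $\gamma<\min\{\sqrt\lambda,2\}$,
\begin{equation}\label{decay}
cK_1(r)\le q\le Ce^{-r},\qquad cK_0(\sqrt\lambda\,r)\le1-f\le Ce^{-\gamma r}.
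\end{equation}
The upper bounds also hold for all derivatives.

Let $v=(\psi,A)$ be a configuration of finite energy, bounded together with its derivatives. We write perturbations as $w=(\xi,\alpha)\in H^1=H^1(\R^2;\C\times\R^2)$, and $\langle\cdot,\cdot\rangle$ is the real $L^2$ product. The map $w\mapsto\E(v+w)$ is a continuous polynomial of degree four on $H^1$. Set
\[
g_\chi(v)=(i\chi\psi,\nabla\chi)\quad(\chi\in H^2),\qquad G_vw=\dv\alpha-\im(\bar\psi\xi).
\]
Then $\langle w,g_\chi(v)\rangle=-\int\chi\,G_vw$, so that $G_vw=0$ means orthogonality to the gauge directions. Expanding the energy and integrating by parts once, we find
\begin{equation}\label{Q}
\begin{split}
Q_v(w):={}&\E''(v)[w,w]+\|G_vw\|_2^2\\
={}&\int|\nabla_A\xi|^2+|\nabla\alpha|^2+|\psi|^2|\alpha|^2+\tfrac\lambda2(|\psi|^2-1)|\xi|^2\\
&\quad+\lambda(\re\bar\psi\xi)^2+(\im\bar\psi\xi)^2-4\alpha\cdot\im(\bar\xi\nabla_A\psi).
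\end{split}
\end{equation}
This formula does not require $v$ to be a solution.

If $v+w$ is a weak solution and $\dv\alpha$ is a zero order expression in $\xi$, as when $G_vw=0$, then \eqref{GL} is an elliptic system for $w$. Local estimates show that $w$ is smooth and tends to zero at infinity. Hence $v+w$ has the degree of $v$.

\begin{lemma}\label{basic}
Let $v=v_n$, $Q=Q_v$ and $G=G_v$.
\begin{itemize}
\item[i)] $Q$ is a compact perturbation of a coercive form on $H^1$. Hence it is coercive on any closed subspace on which it is positive definite.
\item[ii)] If $Z$ is in the kernel of $Q$, then $GZ=0$ and $\E''(v)Z=0$.
\item[iii)] If $w$ is a small critical point of $\E(v+w)+\frac12\|Gw\|_2^2$, then $Gw=0$ and $v+w$ solves \eqref{GL}.
\end{itemize}
\end{lemma}

\begin{proof}
Claim i) follows from \eqref{Q}, since $|\psi|\to1$, $A\to0$ and $\nabla_A\psi\to0$ at infinity. Next,
\[
Gg_\chi(v+w)=\Delta\chi-(|\psi|^2+\re\bar\psi\xi)\chi
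\]
is an isomorphism from $H^2$ onto $L^2$ when $w$ is small. Since $\E$ is gauge invariant, testing with $g_\chi(v)$ in ii) and with $g_\chi(v+w)$ in iii) gives $GZ=0$ and $Gw=0$. The remaining assertions follow.
\end{proof}

The translation modes of a vortex are
\[
T_e=(e\cdot\nabla_A\psi,\ Be^\perp)=\partial_ev-g_{e\cdot A}(v),\qquad e\in\R^2,\quad e^\perp=ie .
\]
They decay exponentially, and $GT_e=0$ by the second equation in \eqref{GL}. We shall use the following results.

\begin{proposition}\label{known}
\begin{itemize}
\item[i)] {\rm\cite{GS}} If $n=\pm1$ and $\lambda>0$, then $\E''(v_n)$ is positive definite on the $L^2$-orthogonal complement of the $g_\chi$ and the $T_e$.
\item[ii)] {\rm\cite[Section 7]{GS}} If $n\ge2$ and $\lambda>1$, then $\E''(v_n)$ has a negative direction in each of the angular frequencies $2,\dots,n$.
\item[iii)] {\rm\cite{T2,JT}} If $\lambda=1$, then $v_n$ minimizes the energy in degree $n$.
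\end{itemize}
\end{proposition}

Any $w$ can be written as $w'+g_\chi$ with $Gw'=0$, and then $Q(w)=\E''(v_n)[w',w']+\|Gg_\chi\|_2^2$. So i) and Lemma \ref{basic} give
\begin{equation}\label{coer1}
Q_{v_{\pm1}}(w)\ge c\|w\|_{H^1}^2\qquad\text{if }\langle w,T_e\rangle=0\text{ for all }e .
\end{equation}

We close the section with the interaction of two distant vortices; compare \cite{GS2}.

\begin{lemma}\label{inter}
Let $\lambda>1$ and let $B$ be the field of $v_1$. There is $\beta>0$ such that, as $|p|\to\infty$,
\[
\int\nabla B\cdot\nabla B(\cdot-p)+B\,B(\cdot-p)=\beta K_0(|p|)+O(e^{-3|p|/2}).
\]
\end{lemma}

\begin{proof}
The function $S=-\Delta B+B=2ff'q+(1-f^2)B$ is radial, and $0<S\le Ce^{-2r}$ by \eqref{decay}. The integral equals
\[
\frac1{2\pi}\iint K_0(|p+x-y|)S(x)S(y)\,dx\,dy .
\]
If $r+r'<|p|$, the mean of $K_0(|p+x-y|)$ over $|x|=r$, $|y|=r'$ is $I_0(r)I_0(r')K_0(|p|)$. On the set $|x|+|y|\ge|p|$, both $S(x)S(y)$ and $K_0(|p|)\,(I_0S)(x)\,(I_0S)(y)$ are at most $Ce^{-3|p|/2}e^{-(|x|+|y|)/2}$. Since $K_0\in L^1(\R^2)$, the claim holds with $\beta=\frac1{2\pi}(\int I_0S)^2$.
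\end{proof}

\section{The effect of the symmetries}\label{s4}

Fix $n\ge0$, and let $X_k$ be the space of those $w\in H^1$ which satisfy \eqref{sym}. It is the fixed space of a finite group of isometries which preserves $\E$. Therefore, if $v$ satisfies \eqref{sym}, critical points on $X_k$ of $\E(v+\cdot)$, or of $\E(v+\cdot)+\frac12\|G_v\cdot\|_2^2$, are critical points on $H^1$.

For $n=0$ the form $Q_{v_0}$ is coercive on all of $H^1$. In the rest of this section $n\ge1$ and $Q=Q_{v_n}$. For $m\ge1$ let $Y_m\subset H^1$ consist of the functions \eqref{mode} with $m$ in place of $k$, and let
\[
Y_0=\{(\phi_1e^{in\theta},\,i\phi_2e^{i\theta})\in H^1:\ \phi_1,\phi_2\text{ real and radial}\}.
\]
These spaces are mutually orthogonal for $Q$, and $X_k$ is the closed sum of $Y_0,Y_k,Y_{2k},\dots$ The translation modes have frequency one and so are excluded.

Let $b=rq\in(0,n)$. For $m\ge1$, the restriction of \eqref{Q} to $Y_m$ is
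\begin{equation}\label{Qm}
\begin{split}
Q_m(\phi)=\int_{\R^2}&|\phi'|^2+\mathcal M(r)\phi\cdot\phi\\
&+\frac{(m-b)^2\phi_1^2+(m+b)^2\phi_2^2+(m-1)^2\phi_3^2+(m+1)^2\phi_4^2}{r^2}.
\end{split}
\end{equation}
The matrix $\mathcal M$ is independent of $m$, because the zero order terms in \eqref{Q} depend on $\theta$ only through $m\theta$. The domain of $Q_m$ is the same for all $m>n$, and it is contained in that of $Q_n$. Consequently
\begin{equation}\label{mono}
Q_{m'}(\phi)>Q_m(\phi)\qquad\text{if }m'>m\ge n,\ \phi\ne0 .
\end{equation}

\subsection{The radial mode}

For $s\ge1$ put $f_s(r)=f(sr)$ and $q_s(r)=sq(sr)$. By \eqref{ode},
\begin{equation}\label{scaled}
-\Delta f_s+q_s^2f_s=\tfrac\lambda2s^2(1-f_s^2)f_s,\qquad-\Delta q_s+r^{-2}q_s+s^2f_s^2q_s=0 .
\end{equation}
The next lemma is essentially contained in \cite{GS}.

\begin{lemma}\label{radial}
For every $\lambda>0$ the form $Q$ is coercive on $Y_0$.
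\end{lemma}

\begin{proof}
Let $P_1=rf'>0$ and $P_2=rB>0$. Differentiating \eqref{scaled} at $s=1$, we get
\begin{align*}
-\Delta P_1+\bigl(q^2+\tfrac\lambda2(3f^2-1)\bigr)P_1-2qfP_2&=\lambda(1-f^2)f,\\
-\Delta P_2+(r^{-2}+f^2)P_2-2qfP_1&=2f^2q .
\end{align*}
The left hand side is the operator associated with $Q$ on $Y_0$. Let $\phi_i\in C_c^\infty(0,\infty)$ and $\tau_i=\phi_i/P_i$. Multiplying the equations by $P_i\tau_i^2$ and integrating, we obtain
\[
Q=\int P_1^2\tau_1'^2+P_2^2\tau_2'^2+2qfP_1P_2(\tau_1-\tau_2)^2+\lambda(1-f^2)fP_1\tau_1^2+2f^2qP_2\tau_2^2 .
\]
By density and Fatou's lemma, $Q$ is positive definite on $Y_0$. Lemma \ref{basic} concludes the proof.
\end{proof}

\begin{proposition}\label{largek}
Let $\lambda>1$. There are $k_1$ and $c>0$ such that $Q(w)\ge c\|w\|_{H^1}^2$ for all $k\ge k_1$ and all $w\in X_k$.
\end{proposition}

\begin{proof}
By \eqref{Q} and \eqref{decay} we have $\mathcal M(r)\ge1-Ce^{-r}$. So \eqref{Qm} is positive definite for all $m\ge k_1$ if $k_1$ is large. Now apply Lemma \ref{basic} to the closed sum of $Y_0$ and of all the $Y_m$ with $m\ge k_1$.
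\end{proof}

To vary $\lambda$ we need a curve of radial solutions. Uniqueness of radial vortices is the subject of \cite{ABG,Mu}; we include a short proof of what is used here.

\begin{lemma}\label{curve}
The minimizer $v_n^\lambda$ is unique, and the map $\lambda\mapsto v_n^\lambda-v_n^1$ is analytic from $(0,\infty)$ to $H^2$.
\end{lemma}

\begin{proof}
Let $(f,q)$ and $(\tilde f,\tilde q)$ come from two minimizers, and put $D_1=f_s-\tilde f$ and $D_2=\tilde q-q_s$. For $s>1$, \eqref{scaled} gives
\begin{align*}
-\Delta D_1+\bigl(q_s^2+\tfrac\lambda2(f_s^2+f_s\tilde f+\tilde f^2-1)\bigr)D_1&>(\tilde q+q_s)\tilde fD_2,\\
-\Delta D_2+(r^{-2}+\tilde f^2)D_2&>(f_s+\tilde f)q_sD_1 .
\end{align*}
Fix $R$, independent of $s$, so large that on $[R,\infty)$ the coefficients on the left exceed those on the right. By Proposition \ref{profiles} and \eqref{decay}, $D_1,D_2\ge0$ for large $s$.

Suppose that $D_1,D_2\ge0$ for some $s>1$. The strong maximum principle and comparison with $I_n$ and $I_1$ give $D_1\ge cr^n$ and $D_2\ge cr$ on $(0,R]$. So both stay nonnegative on $(0,R]$ for slightly smaller $s$. They also stay nonnegative on $[R,\infty)$, because $\min\{D_1,D_2\}$ tends to zero and cannot have a negative minimum there. We can thus decrease $s$ down to $1$. Exchanging the two minimizers, we get uniqueness.

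Let now $\lambda_j\to\lambda$. The energies of $v_n^{\lambda_j}$ are bounded and the potentials are divergence free. By elliptic estimates a subsequence converges in $C^1_{\rm loc}$, and by lower semicontinuity the limit is a minimizer, hence equals $v_n^\lambda$. Since $f$ and $a$ are monotone, $w_j=v_n^{\lambda_j}-v_n^\lambda\in Y_0\cap H^2$ tends to zero uniformly. Subtracting the equations and using Lemma \ref{radial}, we get
\[
\|w_j\|_{H^2}\le C|\lambda_j-\lambda|+o(1)\|w_j\|_{H^1},
\]
so $w_j\to0$ in $H^2$. Near $\lambda$ the curve therefore coincides with the one given by the analytic implicit function theorem in $Y_0\cap H^2$.
\end{proof}

\subsection{The unstable modes above the degree}

\begin{proposition}\label{negative}
Let $n\ge3$, $M=\lfloor n/3\rfloor$, and let $\lambda$ be large. Then $Q_k$ takes negative values for every $k$ as in \eqref{range}, and $Q$ is negative definite on a real space of dimension $M(M+1)$.
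\end{proposition}

\begin{proof}
\textit{1.} Let $\kappa=\sqrt{\lambda/2}$, $\hat f=f(\cdot/\kappa)$ and $\hat A=\kappa^{-1}A(\cdot/\kappa)$. The competitor $f=\min\{1,\kappa r\}$, $a=\min\{1,r^2\}$ shows that $\E(v_n)\le C\log\lambda$. Since $2\pi r|A|=\int_{|x|<r}B$, we have $|A|\le\|B\|_2$. Hence $\hat A\to0$ uniformly as $\lambda\to\infty$. Along subsequences, $\hat fe^{in\theta}$ converges locally uniformly to a smooth function $Fe^{in\theta}$ with
\[
-\Delta F+n^2r^{-2}F=(1-F^2)F,\qquad0\le F\le1 .
\]
Let $\xi$ be a Schwartz function which contains only Fourier modes $e^{ij\theta}$ with $j<n$. Then $(e^{-in\theta}\xi)^2$ has zero mean on circles, and \eqref{Q} gives
\begin{equation}\label{limit}
\begin{split}
Q\bigl(\xi(\kappa\,\cdot),0\bigr)&=\int|\nabla_{\hat A}\xi|^2+\bigl((2+\lambda^{-1})\hat f^2-1\bigr)|\xi|^2\\
&\longrightarrow\int|\nabla\xi|^2+(2F^2-1)|\xi|^2 .
\end{split}
\end{equation}

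\textit{2.} We claim that
\begin{equation}\label{upper}
F^2\le r^2/n^2\qquad\text{and}\qquad F^2\le r^3/108 .
\end{equation}
Let $0<\nu\le n$, $t=\nu^2/r^2$, $D=t\,d/dt$ and $g=P(t)^{-1/2}$, where $P$ is a polynomial with positive coefficients and $P(0)=1$. A computation gives
\begin{multline*}
r^2P^2g^{-1}\bigl(-\Delta g+\nu^2r^{-2}g-(1-g^2)g\bigr)\\
=2P\,D^2P-3(DP)^2+\nu^2P\Bigl(P-\frac{P-1}t\Bigr).
\end{multline*}
For $\nu=n$ and $P=1+t$, the right hand side is $(n^2+2)t+(n^2-1)t^2$. For $\nu=3$ and $P=1+t+\frac{11}9t^2+t^3$, it is
\[
\tfrac{79}9t^2+\tfrac{217}9t^3+\tfrac{443}{81}t^4+\tfrac79t^5 .
\]
In both cases it is positive, and so
\[
\bigl(r(gF'-Fg')\bigr)'\ge rgF(F^2-g^2).
\]
Suppose that $(r_1,r_2)$ is a maximal interval on which $F>g$. The Wronskian $r(gF'-Fg')$ is nonnegative at $r_1$, also when $r_1=0$. Hence $F/g$ increases on the interval, so that $r_2=\infty$ and $\lim F/g>1$. This is impossible, since $F\le1$ and $g\to1$. Thus $F^2\le1/P$. Now \eqref{upper} follows from $1+t\ge t$ and $1+t+t^2+t^3\ge4t^{3/2}$.

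\textit{3.} Take $\xi=\bar xe^{-r^2/8}$, so that $(\xi,0)\in Y_{n+1}$. We have $\int|\nabla\xi|^2=\frac12\int|\xi|^2$ and $\int r^3|\xi|^2=15\sqrt\pi\int|\xi|^2$. By \eqref{upper}, the limit in \eqref{limit} is at most
\[
\frac{5\sqrt\pi-9}{18}\int|\xi|^2,
\]
which is negative because $25\pi<81$. This settles $k=n+1$.

The operator $-\Delta+2r^2/n^2$ has the eigenvalues $\sqrt8\,(N+1)/n$, $N\ge0$. The $N$-th eigenspace has complex dimension $N+1$, involves only the modes $|j|\le N$, and contains $\bar x^Ne^{-r^2/(\sqrt2\,n)}$, which gives an element of $Y_{n+N}$. For $N+1\le M$ the eigenvalue is less than $1$. The remaining claims now follow from \eqref{limit} and the first bound in \eqref{upper}.
\end{proof}

\subsection{Bifurcation: proof of Theorem \ref{bif}}

We use the following criterion \cite{FPR}. Let $\F(\lambda,\cdot)$, $\lambda\in[\lambda_-,\lambda_+]$, be a $C^2$ family of functionals on a separable Hilbert space, having $0$ as a critical point. Assume that the Hessians at $0$ are compact perturbations of coercive forms, and that at $\lambda_\pm$ they are invertible with different Morse indices. Then nonzero critical points accumulate at $(\lambda,0)$ for some $\lambda\in(\lambda_-,\lambda_+)$.

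\begin{proof}[Proof of Theorem \ref{bif}]
On $X_k$ consider
\[
\F(\lambda,w)=\E(v_n^\lambda+w)+\tfrac12\|G_{v_n^\lambda}w\|_2^2 .
\]
It is analytic by Lemma \ref{curve}, and its Hessian at $0$ is $Q$.

At $\lambda=1$ we have $Q_n\ge0$ by Proposition \ref{known}. By \eqref{mono} and Lemmas \ref{basic} and \ref{radial}, $Q$ is then coercive on $X_k$. By the analytic Fredholm theorem, the values of $\lambda$ at which $Q$ has a kernel in $X_k$ are isolated. Define
\[
\lambda_{n,k}=\inf\{\lambda\ge1:\ Q_k\text{ takes negative values}\}.
\]
This number is larger than $1$, and it is finite by Proposition \ref{negative}. For $1\le\lambda\le\lambda_{n,k}$ we have $Q_k\ge0$, so $Q_m$ is coercive for each $m>k$. This shows that $\lambda_{n,k+1}>\lambda_{n,k}$. It also shows that at $\lambda_{n,k}$ the kernel of $Q$ in $X_k$ is contained in $Y_k$.

Just to the left of $\lambda_{n,k}$ the Hessian is invertible with index zero. Just to the right it is invertible with constant index, and this index is positive by the definition of $\lambda_{n,k}$. Hence the kernel at $\lambda_{n,k}$ is nontrivial. By Lemma \ref{basic} its elements lie in the kernel of $\E''(v_n)$ and are orthogonal to the gauge directions. Having frequency $k$, they are also orthogonal to the translations. So the vortex is degenerate.

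By the criterion above, nonzero critical points of $\F$ accumulate at $(\lambda_{n,k},0)$. After a Lyapunov--Schmidt reduction they form a semianalytic set in a space of finite dimension. The curve selection lemma gives an analytic arc $s\mapsto(\lambda(s),w(s))$ of critical points, issuing from $(\lambda_{n,k},0)$, with $w(s)\neq0$ for $s>0$. Write $w(s)=s^jZ+O(s^{j+1})$ with $Z\ne0$. Then $Z$ is in the kernel, so $Z\in Y_k$, and $\e=s^j$ gives \eqref{expansion}. By Lemma \ref{basic} these critical points yield solutions of degree $n$.

It remains to see that they are nonradial. Write $Z=(\xi,\alpha)$ and $v_n=(\psi,A)$. The first order variations of $|\psi|^2$ and $B$ are $2\re\bar\psi\xi$ and $\curl\alpha$. Each is a radial function times $\cos k\theta$. Suppose that both vanish. Then $\xi=i\chi\psi$ with $\chi$ real, and the linearization of the second equation in \eqref{GL} gives $f^2(\nabla\chi-\alpha)=0$ away from the origin. So $\chi\in H^2$ and $Z=g_\chi$, which together with $GZ=0$ forces $Z=0$. This contradiction shows that, for small $\e>0$, the modulus or the field of $u(\e)$ is not radial about the origin.

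Finally, radial symmetry about another point, combined with \eqref{sym}, would make $1-|\psi|^2$ invariant under a translation. This is impossible for a nonzero function in $L^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{index}]
Since $\E''(v_n)\le Q$, the bound $M(M+1)$ is contained in Proposition \ref{negative}. By Propositions \ref{known} and \ref{negative}, each frequency $2,\dots,n+1$ carries a negative direction. By rotational invariance each contributes at least two to the index.
\end{proof}

\section{Solutions of arbitrary degree}\label{s5}

In this section $\lambda>1$ and $n\ge0$ are fixed and $k$ is large. Negative degrees are obtained by conjugation. The constants $c,C$ do not depend on $k$. We fix $\delta\in(0,\frac1{10})$ with $\gamma:=1+4\delta<\sqrt\lambda$, and we put $\sigma=\sin(\pi/k)$.

\subsection{A balanced neutral configuration}

Given $z=(r_0,\dots,r_6,s_0,s_3,s_6)\in\R^{10}$, let $\mathcal P$ be the set formed by the origin and by the $10k$ points described in Remark \ref{shape}. To each $p\in\mathcal P$ we attach a degree $n_p$, equal to $n$ at the origin and given by the table elsewhere. The entries of the table add up to zero, so $\sum n_p=n$.

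Put $h_j=r_j-r_{j-1}$ for $1\le j\le6$. For $j\in\{0,3,6\}$ put $t_j=s_j-r_j\cos(\pi/k)$ and
\[
d_j=|r_j-s_je^{i\pi/k}|=(\sigma^2r_j^2+t_j^2)^{1/2}.
\]
The interaction of nearest neighbours in one period is
\begin{equation}\label{U}
U(z)=-\sum_{j=1}^6K_0(h_j)-2K_0(d_0)+2K_0(d_3)+2K_0(d_6).
\end{equation}

\begin{lemma}\label{model}
For large $k$, $U$ has a critical point $z^0$ at which
\[
t_j=0,\qquad\ell:=d_0=(\mu_*+o(1))/\sigma,\qquad h_j=\ell+\log k+O(1),
\]
and $\|D^2U(z^0)^{-1}\|\le k^Ce^{\ell}$.
\end{lemma}

\begin{proof}
We use the linear coordinates $(r_0,h_j,t_j)$. The function $U$ is even in each $t_j$. So at $t=0$ the derivatives $\partial_{t_j}U$ vanish, as do the mixed second derivatives involving a $t_j$, while $|\partial_{t_j}^2U|=2K_1(d_j)/d_j$. Since $K_0'=-K_1$, the other derivatives at $t=0$ are
\begin{align*}
\partial_{r_0}U&=2\sigma\bigl(K_1(d_0)-K_1(d_3)-K_1(d_6)\bigr),\\
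\partial_{h_j}U&=K_1(h_j)-2\sigma\bigl(K_1(d_3)+K_1(d_6)\bigr),&&j=1,2,3,\\
\partial_{h_j}U&=K_1(h_j)-2\sigma K_1(d_6),&&j=4,5,6.
\end{align*}
Introduce $(\mu,y)\in(0,\infty)\times\R^6$ by
\[
r_0=\mu/\sigma^2,\qquad h_j=\mu/\sigma-\log(2\sigma)+y_j .
\]
Then $d_0=\mu/\sigma$, and $d_3-d_0\to3\mu$, $d_6-d_0\to6\mu$ in $C^1_{\rm loc}$ as $k\to\infty$. Recall that
\[
K_1(r)\sim\sqrt{\pi/(2r)}\,e^{-r},\qquad(\log K_1)'(r)=-1-\tfrac1{2r}+O(r^{-2}).
\]
It follows that the seven derivatives above, divided by $2\sigma K_1(d_0)$, converge in $C^1_{\rm loc}$ to
\[
1-e^{-3\mu}-e^{-6\mu},\qquad e^{-y_j}-e^{-3\mu}-e^{-6\mu}\ \ (j\le3),\qquad e^{-y_j}-e^{-6\mu}\ \ (j\ge4).
\]
This map vanishes at $\mu=\mu_*$, $y_1=y_2=y_3=0$, $y_4=y_5=y_6=6\mu_*$. Its Jacobian there is triangular and invertible. Hence the zero persists for large $k$, with uniformly invertible Jacobian. The changes of variables cost only powers of $k$, and the bound on the Hessian follows.
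\end{proof}

From now on $\ell$ is the number in Lemma \ref{model}, which is comparable to $k$. We restrict $z$ to the ball
\[
\mathcal B=\{|z-z^0|\le\e_k\},\qquad\e_k=e^{-\sqrt k}.
\]
Notice that $k^C\e_k\to0$ and $k^Ce^{-c\ell}/\e_k\to0$ for all $c,C>0$.

All the radii are $r_0(1+O(1/k))$, and $s_j=r_j+O(1)$. Consider two points of $\mathcal P\setminus\{0\}$ with indices $j,j'$ whose arguments differ by $i\pi/k$, $0\le i\le k$. By the law of cosines their distance is at least
\[
(1-o(1))\,\ell\,\bigl((j-j')^2+\min\{i,2\}^2\bigr)^{1/2}.
\]
So all distances in $\mathcal P$ exceed $1.4\,\ell$, except for the $12k$ pairs counted in $kU$. For those pairs the distance is at least $\ell-1$.

\subsection{The approximate solution}

For $p\in\mathcal P$ let $(\psi_p,A_p)=v_{n_p}(\cdot-p)$. Put $f_p=|\psi_p|$, $B_p=\curl A_p$, and let $J_p=\curl^*B_p=\im(\bar\psi_p\nabla_{A_p}\psi_p)$. Write $p^0$ for the position of $p$ when $z=z^0$. Fix a smooth function $\zeta$ which is $0$ on $[0,2]$ and $1$ on $[3,\infty)$, and define
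\begin{gather*}
V_z=\Bigl(e^{i\Gamma_z}\prod_p\psi_p,\ \sum_pA_p+\nabla\Gamma_z\Bigr),\\
\Gamma_z(x)=\sum_{p\ne0}n_p\,\zeta(|x-p^0|)\Arg\frac{x-p^0}{x-p}.
\end{gather*}
Then $V_z$ has degree $n$ and satisfies \eqref{sym}. The gauge $\Gamma_z$ freezes the phase of the factor $\psi_p$ outside the disc $|x-p^0|<3$. Thus the derivatives of that factor, and of its potential, with respect to $z$ decay exponentially away from $p^0$. Consequently $z\mapsto V_z-V_{z^0}$ is a smooth map from $\mathcal B$ to $X_k$, and each of its derivatives is bounded by a power of $k$. The coefficients of the polynomial $\E(V_{z^0}+\cdot)$ are also bounded by $k^C$.

\begin{lemma}\label{approx}
Uniformly for $z\in\mathcal B$, we have $\|\E'(V_z)\|_2\le e^{-4\ell/5}$ and
\[
\E(V_z)=\E(v_n)+10k\,\E(v_1)+\beta k\,U(z)+O(e^{-(1+2\delta)\ell}).
\]
\end{lemma}

\begin{proof}
Both quantities are gauge invariant, so we drop $\Gamma_z$ and write $V_z=(\psi,A)$. Put $\rho_p=|x-p|$. By \eqref{decay},
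\[
|\nabla_{A_p}\psi_p|+|J_p|+|B_p|\le Ce^{-\rho_p},\qquad1-f_p^2+|\nabla f_p|\le Ce^{-\gamma\rho_p}.
\]
We also have
\begin{equation}\label{prod}
0\le\sum_p(1-f_p^2)-\Bigl(1-\prod_pf_p^2\Bigr)\le\sum_{p\ne p'}(1-f_p^2)(1-f_{p'}^2).
\end{equation}

Each $(\psi_p,A_p)$ is a solution. By the product rule for $\nabla_A$, the error in the first equation of \eqref{GL} is bounded by $\sum_{p\ne p'}|\nabla_{A_p}\psi_p||\nabla_{A_{p'}}\psi_{p'}|$ plus $\frac\lambda2$ times the quantity \eqref{prod}. The error in the second equation is $\sum_pJ_p(1-\prod_{p'\ne p}f_{p'}^2)$. Both are at most $C\sum_{p\ne p'}e^{-\rho_p-\rho_{p'}}$. Since $\rho_p+\rho_{p'}\ge\ell-1$, the first claim follows.

For the energy we use the identity
\[
|\nabla_A\psi|^2=\Bigl|\nabla\prod_pf_p\Bigr|^2+\sum_p\frac{|J_p|^2}{f_p^2}\prod_{p'\ne p}f_{p'}^2+\sum_{p\ne p'}J_p\cdot J_{p'}\prod_{p''\ne p,p'}f_{p''}^2 .
\]
Together with \eqref{prod}, it shows that the energy density of $V_z$ equals the sum of the individual densities, plus
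\begin{equation}\label{cross}
\frac12\sum_{p\ne p'}\bigl(\nabla B_p\cdot\nabla B_{p'}+B_pB_{p'}\bigr),
\end{equation}
plus a remainder. The remainder is bounded by at most $k^C$ terms of the forms $e^{-\gamma(\rho_p+\rho_{p'})}$ and $e^{-\rho_p-\rho_{p'}-\gamma\rho_{p''}}$, with $p,p',p''$ distinct. As $\gamma\le2$,
\[
e^{-\rho_p-\rho_{p'}-\gamma\rho_{p''}}\le e^{-\gamma(\rho_p+\rho_{p''})}+e^{-\gamma(\rho_{p'}+\rho_{p''})}.
\]
So the integral of the remainder is $O(k^Ce^{-(1+3\delta)\ell})$.

In \eqref{cross}, the pairs containing the origin contribute $O(e^{-ck^2})$. To the other pairs we apply Lemma \ref{inter}. The nearest neighbours give $\beta kU(z)+O(ke^{-3\ell/2})$, and the rest give $O(k^2e^{-1.4\ell})$.
\end{proof}

\subsection{The linearized problem}

In this subsection the points $p$ are taken at $z=z^0$. Put $V=V_{z^0}=(\psi^0,A^0)$ and $G=G_V$. Choose cut-off functions $\eta_p=\eta(|x-p|/\ell)$, with $\eta=1$ on $[0,\frac14]$ and $\eta=0$ on $[\frac13,\infty)$, such that $\eta_\infty=(1-\sum\eta_p^2)^{1/2}$ is smooth.

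On the disc $|x-p|\le\ell/3$ define $e^{i\Theta_p}=\prod_{p'\ne p}\psi_{p'}/f_{p'}$. By \eqref{decay}, on this disc
\begin{equation}\label{local}
(e^{-i\Theta_p}\psi^0,\ A^0-\nabla\Theta_p)=(\psi_p,A_p)+O(e^{-\ell/2})\quad\text{in }C^1 .
\end{equation}
For $w=(\xi,\alpha)\in X_k$ put $w_p=\eta_p(e^{-i\Theta_p}\xi,\alpha)$. The piece at the origin belongs to $X_k$, because $e^{i\Theta_0}$ is a product of phases of $x^k-r_j^k$ and $x^k+s_j^k$ and of their inverses.

For $p\ne0$ let $T_{p,e}$ be the translation modes of $(\psi_p,A_p)$. Since $w$ and $V$ satisfy \eqref{sym}, the number $\langle w_p,T_{p,e}\rangle$ does not change when an element of the dihedral group acts on both $p$ and $e$. Every $p$ lies on a mirror line of the group, so this number vanishes when $e\perp p$. When $e=p/|p|$, it depends only on the orbit of $p$. We obtain ten linear functionals $\Lambda_1,\dots,\Lambda_{10}$ on $X_k$, one for each coordinate of $z$. Set
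\[
W=\{w\in X_k:\ Gw=0,\ \Lambda_1w=\dots=\Lambda_{10}w=0\}.
\]

\begin{lemma}\label{coer}
For large $k$ and all $w\in W$, we have $\E''(V)[w,w]\ge k^{-C}\|w\|_{H^1}^2$.
\end{lemma}

\begin{proof}
On $W$ the left hand side equals $Q_V(w)$. By \eqref{Q} and the IMS localization formula,
\[
Q_V(w)\ge\sum_pQ_V(\eta_pw)+Q_V(\eta_\infty w)-C\ell^{-2}\|w\|_2^2 .
\]
On the support of $\eta_\infty$ both $1-|\psi^0|$ and $|\nabla_{A^0}\psi^0|$ are uniformly small. So $Q_V(\eta_\infty w)\ge\frac12\|\eta_\infty w\|_2^2$. By gauge covariance and \eqref{local},
\[
Q_V(\eta_pw)\ge Q_{(\psi_p,A_p)}(w_p)-o(1)\|w_p\|_{H^1}^2\ge c\|\eta_pw\|_2^2 .
\]
Here we used \eqref{coer1} for $p\ne0$. For $p=0$ we used Proposition \ref{largek}, or the coercivity of $Q_{v_0}$ if $n=0$. Thus $Q_V(w)\ge c\|w\|_2^2$. On the other hand \eqref{Q} gives $Q_V(w)\ge\frac12\|\nabla w\|_2^2-k^C\|w\|_2^2$. The two bounds imply the claim.
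\end{proof}

Let $H^2_{\rm odd}$ and $L^2_{\rm odd}$ be the spaces of real functions which are odd and $2\pi/k$-periodic in $\theta$. The operator $G$ maps $X_k$ into $L^2_{\rm odd}$. If $\chi\in H^2_{\rm odd}$ and $u\in V+X_k$, then $g_\chi(u)\in X_k$.

\begin{lemma}\label{span}
Let $k$ be large, $z\in\mathcal B$, and $u=V_z+w$ with $w\in X_k$ and $\|w\|_{H^1}\le\e_k$. Then
\[
X_k=W+\{g_\chi(u):\chi\in H^2_{\rm odd}\}+\operatorname{span}\{\partial_{z_1}V_z,\dots,\partial_{z_{10}}V_z\}.
\]
\end{lemma}

\begin{proof}
It suffices to show that the map
\[
H^2_{\rm odd}\times\R^{10}\to L^2_{\rm odd}\times\R^{10},\qquad(\chi,c)\mapsto(G,\Lambda)\Bigl(g_\chi(u)+\sum_jc_j\partial_{z_j}V_z\Bigr)
\]
is onto. We first compute its four blocks when $z=z^0$ and $u=V$.

The first block is $Gg_\chi=(\Delta-|\psi^0|^2)\chi$. The partition used in Lemma \ref{coer} shows that $-\Delta+|\psi^0|^2\ge c$, so this block has a uniformly bounded inverse. The block $G\partial_{z_j}V_z$ is bounded by $k^C$. The modes $T_{p,e}$ decay exponentially and are orthogonal to the gauge directions of $(\psi_p,A_p)$. Hence \eqref{local} gives $|\Lambda_ig_\chi|\le e^{-c\ell}\|\chi\|_{H^2}$.

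For the last block, move a single vortex in the direction $e$, together with its term in $\Gamma_z$. The derivative is $-T_{p,e}$ plus an exponentially decaying gauge direction. On the support of $\eta_p$ the derivatives of the other factors are exponentially small. Therefore
\[
\Lambda_i\,\partial_{z_j}V_z=-\|T_e\|_2^2\,\delta_{ij}+O(e^{-c\ell}),
\]
where $T_e$, $|e|=1$, is a translation mode of $v_1$.

The map is thus triangular up to an exponentially small term, and its inverse is bounded by $k^C$. Passing to general $(z,u)$ changes it by at most $k^C\e_k$ in norm, so it remains invertible.
\end{proof}

\subsection{Conclusion: proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
\textit{1.} Let $z\in\mathcal B$. By Lemma \ref{coer}, the Hessian of $\E(V_z+\cdot)$ is bounded below by $k^{-C}$ on the ball $\{w\in W:\|w\|_{H^1}\le\e_k\}$. By Lemma \ref{approx}, its gradient at $0$ has norm at most $e^{-4\ell/5}$. So this functional has a unique minimum point $w(z)$ in the ball. That point is interior, and
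\[
\|w(z)\|_{H^1}\le k^Ce^{-4\ell/5},\qquad|\E(V_z+w(z))-\E(V_z)|\le k^Ce^{-8\ell/5}.
\]
The map $z\mapsto w(z)$ is smooth by the implicit function theorem. Differentiating the equation $\E'(V_z+w(z))|_W=0$ repeatedly, we see that each of its derivatives is bounded by a power of $k$. Define $\Phi$ and $\mathcal R$ by
\[
\Phi(z)=\E(V_z+w(z))=\E(v_n)+10k\,\E(v_1)+\beta k\bigl(U(z)+\mathcal R(z)\bigr).
\]
Then on $\mathcal B$ we have $|\mathcal R|\le e^{-(1+2\delta)\ell}$, and $|D^s\mathcal R|\le k^{C_s}$ for every $s$.

\textit{2.} We apply the interpolation inequality on the ball $\mathcal B$,
\[
\|\nabla\mathcal R\|_\infty\le C_s\bigl(\|\mathcal R\|_\infty^{1-1/s}\|D^s\mathcal R\|_\infty^{1/s}+\e_k^{-1}\|\mathcal R\|_\infty\bigr),
\]
with a fixed $s$ such that $(1+2\delta)(1-1/s)>1+\delta$. For large $k$ it gives $|\nabla\mathcal R|\le e^{-(1+\delta)\ell}$.

Let $H=D^2U(z^0)$. On $\mathcal B$ we have $|D^3U|\le Ce^{-\ell}$. By Lemma \ref{model}, for $z\in\partial\mathcal B$ and large $k$,
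\begin{align*}
|\nabla(U+\mathcal R)(z)-H(z-z^0)|&\le Ce^{-\ell}\e_k^2+e^{-(1+\delta)\ell}\\
&<k^{-C}e^{-\ell}\e_k\le|H(z-z^0)| .
\end{align*}
Hence the Brouwer degree of $\nabla\Phi$ on $\mathcal B$ is $\pm1$, and $\Phi$ has an interior critical point $z$.

\textit{3.} Let $u_k=V_z+w(z)$. The functional $\E'(u_k)$ vanishes on $W$ by Step 1. It vanishes on each $\partial_{z_j}V_z$, because $\nabla\Phi(z)=0$ and $\partial_{z_j}w\in W$. It vanishes on each $g_\chi(u_k)$ by gauge invariance. By Lemma \ref{span} it vanishes on $X_k$, and therefore on $H^1$. As $Gw(z)=0$, $u_k$ is a smooth solution of \eqref{GL} of degree $n$. Step 1 gives \eqref{energy}, and Lemma \ref{model} gives the description in Remark \ref{shape}.

On the unit disc centred at the point $r_1$, the modulus of $u_k$ is close in $L^2$ to that of a one-vortex. On the image of this disc under the rotation of angle $\pi/k$, it is close to $1$. So the modulus is not radial about the origin. Other centres are excluded as in the proof of Theorem \ref{bif}. Finally, the energies \eqref{energy} tend to infinity, so infinitely many of these solutions are inequivalent.
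\end{proof}

\begin{thebibliography}{99}

\bibitem{ABG} S. Alama, L. Bronsard and T. Giorgi, \emph{Uniqueness of symmetric vortex solutions in the Ginzburg--Landau model of superconductivity}, J. Funct. Anal. 167 (1999).

\bibitem{BC} M. S. Berger and Y. Y. Chen, \emph{Symmetric vortices for the Ginzberg--Landau equations of superconductivity and the nonlinear desingularization phenomenon}, J. Funct. Anal. 82 (1989).

\bibitem{B} H. Brezis, \emph{Some of my favorite open problems}, Rend. Lincei Mat. Appl. 34 (2023).

\bibitem{BMR} H. Brezis, F. Merle and T. Rivi\`ere, \emph{Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\R^2$}, Arch. Rational Mech. Anal. 126 (1994).

\bibitem{CLWY} H.-G. Chen, Y. Liu, J. Wei and W. Yang, \emph{On Brezis' open problem 2.4}, arXiv:2610.34979.

\bibitem{dP} M. del Pino, Y. Liu, M. Musso, J. Wei and W. Yang, \emph{Nondegeneracy and Morse index of Ginzburg--Landau vortices}, arXiv:2608.04976.

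\bibitem{FPR} P. M. Fitzpatrick, J. Pejsachowicz and L. Recht, \emph{Spectral flow and bifurcation of critical points of strongly-indefinite functionals. Part I}, J. Funct. Anal. 162 (1999).

\bibitem{GGT} F. Gladiali, M. Grossi and C. Troestler, \emph{Entire radial and nonradial solutions for systems with critical growth}, arXiv preprint, December 2016.

\bibitem{GS} S. Gustafson and I. M. Sigal, \emph{The stability of magnetic vortices}, Comm. Math. Phys. 212 (2000).

\bibitem{GS2} S. Gustafson and I. M. Sigal, \emph{Effective dynamics of magnetic vortices}, Adv. Math. 199 (2006).

\bibitem{JT} A. Jaffe and C. Taubes, \emph{Vortices and Monopoles}, Birkh\"auser, Boston, 1980.

\bibitem{K} N. Kapouleas, \emph{Compact constant mean curvature surfaces in Euclidean three-space}, J. Differential Geom. 33 (1991).

\bibitem{Mi} P. Mironescu, \emph{Les minimiseurs locaux pour l'\'equation de Ginzburg--Landau sont \`a sym\'etrie radiale}, C. R. Acad. Sci. Paris S\'er. I Math. 323 (1996).

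\bibitem{Mu} K. Murakami, \emph{Uniqueness of axisymmetric vortices in the magnetic Ginzburg--Landau equations}, arXiv:2611.11360.

\bibitem{MPW} M. Musso, F. Pacard and J. Wei, \emph{Finite-energy sign-changing solutions with dihedral symmetry for the stationary nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 14 (2012).

\bibitem{N2} \emph{Nondegeneracy of the degree-two magnetic Ginzburg--Landau vortex}, preprint, arXiv:2612.07059.

\bibitem{P} B. Plohr, \emph{The existence, regularity, and behavior of isotropic solutions of classical gauge field theories}, Ph.D. thesis, Princeton University, 1980.

\bibitem{Re} D. Rens, \emph{Computer-assisted Morse indices of nonmagnetic Ginzburg--Landau vortices of degrees four through eight}, arXiv:2612.04434.

\bibitem{R} T. Rivi\`ere, \emph{Towards Jaffe and Taubes conjectures in the strongly repulsive limit}, Manuscripta Math. 108 (2002).

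\bibitem{T1} C. H. Taubes, \emph{Arbitrary $N$-vortex solutions to the first order Ginzburg--Landau equations}, Comm. Math. Phys. 72 (1980).

\bibitem{T2} C. H. Taubes, \emph{On the equivalence of the first and second order equations for gauge theories}, Comm. Math. Phys. 75 (1980).

\bibitem{TW} F. Ting and J. Wei, \emph{Multi-vortex non-radial solutions to the magnetic Ginzburg--Landau equations}, Comm. Math. Phys. 317 (2013).

\end{thebibliography}

\end{document}
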